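\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\rk}{rank}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem}
\newtheorem*{cori}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{On the depth of real algebraic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the restrictions that the degree $d$ of a real algebraic hypersurface $X\subset\RP^n$ imposes on sheets lying deep inside one another.

We prove that $X$ has at most $C(d/\ell)^n$ disjoint \emph{nests} of depth $\ell$, where $C$ depends only on $n$. More generally, the homology that survives across $\ell$ sheets of $X$ has rank at most $C(d/\ell)^n$. For $\ell=1$ this is the order of the Oleinik--Petrovsky--Thom--Milnor bound, and the order is sharp for every $\ell$ and in every homological degree. The underlying geometric fact is that for every $D$ some hypersurface of degree at most $D$ cuts $\RP^n$ into cells, any two points of which can be joined while crossing $X$ only $O(d/D)$ times.

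Concerning Hilbert's Sixteenth Problem, we determine in every dimension, up to a logarithmic factor, the least degree that realizes a given \emph{arrangement} of spheres. We also show that the least degree of a surface containing $\ell$ parallel surfaces of genus $g$ has order $\ell(g+1)^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the degree needed to realize a prescribed position of the sheets of a real algebraic hypersurface. We look for answers up to factors depending only on the dimension, which makes it possible to treat all degrees and all dimensions at once. Throughout, $n\geq 2$, and $C$, $c$ are positive constants that depend only on $n$ and may change from line to line.

\subsection{Nests}
The first part of Hilbert's Sixteenth Problem asks for the number and the relative position of the components of a nonsingular curve in $\RP^2$, or surface in $\RP^3$, of given degree $d$; see \cite{DK} for a survey. Lerario and Lundberg \cite{LL} considered the problem for rational lemniscates. There the position is unrestricted: every arrangement of $N$ circles is isotopic to a lemniscate of degree $N$, which is a real curve of degree $2N$. But a general curve of that degree has room for order $N^2$ components, and one would like to know what an arrangement really costs.

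Let $X\subset\RP^n$ be a nonsingular hypersurface of degree $d$. A \emph{nest of depth $\ell$} is a sequence of $\ell$ compact domains, each bounded by a component of $X$ and each contained in the interior of the next. Two nests are \emph{disjoint} if their largest domains are.

Two kinds of restrictions on nests are classical. The first kind bounds the amount of topology: by the inequalities of Harnack, Oleinik--Petrovsky, Thom and Milnor \cite{PO, Thom, Milnor}, the sum $b(X)$ of the Betti numbers is $O(d^n)$. The second kind comes from B\'ezout's theorem, applied to a line or another connected curve through the centers of the nests. For $N$ disjoint nests of depth $\ell$ the resulting bounds have the form
\begin{equation}\label{eq:classical}
N\ell\leq Cd^n\quad\text{and}\quad \ell\leq Cd .
\end{equation}
Rational curves of higher degree improve only the constant in the second bound, since the number of points they can pass through is linear in their degree (compare \cite[Section 1.4]{OK}). In particular, \eqref{eq:classical} allows a surface to have order $d^2$ nests whose depth is proportional to $d$. We show that it can have only boundedly many.

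\begin{thmi}
A nonsingular hypersurface of degree $d$ in $\RP^n$ has at most $C(d/\ell)^n$ pairwise disjoint nests of depth $\ell$.
\end{thmi}

The proof is in Section \ref{sec:packing}. We would like to apply B\'ezout's theorem to a curve of degree $O(N^{1-1/n})$ passing through the $N$ centers. Such curves exist, but they can have order $N$ components, and may consist of tiny loops that cross nothing. Our remedy is to choose the centers and the curve at random. A tiny loop forces a certain Jacobian to vanish nearby, and by a symmetry of the random construction this Jacobian can be produced \emph{before} the center in question is chosen. So either the curve is long, or one hypersurface of low degree visits half of all the nests. In the second case we start again on that hypersurface, in one dimension less.

\subsection{The Thom--Milnor bound at depth $\ell$}
In dimension three and higher there is more to the position of the sheets than nesting. For example, two surfaces of high genus can run parallel to each other. To include this, let $\crs_X(x,y)$ be the least number of times that a path from $x$ to $y$ must cross $X$. We call it the \emph{crossing distance} (the precise definition, which allows $X$ to be singular, is in Section \ref{sec:metrics}). Homology is taken with coefficients in any field. Our main result is the following.

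\begin{thmi}
Let $X\subset\RP^n$ be a hypersurface of degree $d$, and let $A,B\subset\RP^n\setminus X$ be nonempty compact sets at crossing distance at least $\ell\geq1$. Then
\[
\rk\big(H_*(A)\to H_*(\RP^n\setminus B)\big)\leq C\left(\frac{d}{\ell}\right)^n .
\]
Whenever $d\geq4\ell$, this order is attained in each homological degree $0,\dots,n-1$.
\end{thmi}

We say that $X$ contains \emph{$\ell$ parallel copies} of a closed $(n-1)$-manifold $M$, connected or not, if there is an embedding of $M\times[0,\ell+1]$ in $\RP^n$ whose image meets $X$ exactly in $M\times\{1,\dots,\ell\}$.

\begin{cori}
If a nonsingular hypersurface of degree $d$ contains $\ell$ parallel copies of $M$, then $b(M)\leq C(d/\ell)^n$. The least degree of a nonsingular surface in $\RP^3$ containing $\ell$ parallel copies of a connected orientable surface of genus $g$ has order $\ell(g+1)^{1/3}$.
\end{cori}

In other words, up to a constant factor nothing is cheaper than taking $\ell$ nearby level sets of one polynomial. The classical bounds give only $d\geq c\max\{\ell,(\ell g)^{1/3}\}$.

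\subsection{Cutting a hypersurface}
The main theorem holds because, seen at scale $\ell$, a hypersurface of degree $d$ can be replaced by one of degree $O(d/\ell)$.

\begin{thmi}
Let $X\subset\RP^n$ be a hypersurface of degree $d$ and let $D\geq1$. There is a nonzero homogeneous polynomial $P$ of degree at most $D$ such that $\crs_X(x,y)\leq Cd/D$ whenever $x,y\notin X$ lie in the same component of $\{P\neq0\}$.
\end{thmi}

The proof, in Section \ref{sec:cutting}, first shows that for \emph{every} $P$ only a small fraction of the possible $D^n$ components can have large diameter. An equidistribution argument of Borsuk--Ulam type then finds a $P$ for which none does.

\subsection{Hilbert's Sixteenth Problem for arrangements of spheres}
An \emph{arrangement} $\cA$ is a nonempty finite union of disjoint round spheres in $\R^n\subset\RP^n$. Its isotopy class is encoded by a rooted tree. Let $\deg\cA$ be the least degree of a nonsingular hypersurface isotopic to $\cA$. The \emph{height} of a sphere is the largest depth of a nest in which it is outermost. Let $N_h$ be the number of spheres of height $h$, let $H$ be the largest height, and set
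\[
w(\cA)=\max_{1\leq h\leq H}\, h\,N_h^{1/n}.
\]

\begin{thmi}
For every arrangement $\cA$ in $\RP^n$,
\[
c\,w(\cA)\ \leq\ \deg\cA\ \leq\ C\sum_{h=1}^H N_h^{1/n}\ \leq\ C\,w(\cA)\,(1+\log H).
\]
\end{thmi}

The first two bounds have the same order for arrangements of bounded depth, and for $N$ disjoint nests of depth $\ell$, where the answer is $\ell N^{1/n}$. For $N$ circles in the plane, the Cauchy--Schwarz inequality gives $\deg\cA\leq C\sqrt{NH}$. Thus the lemniscates of \cite{LL} have a degree of optimal order exactly when $H$ is comparable to $N$.

\subsection{Earlier work}
To our knowledge, no general bound of better order than \eqref{eq:classical} has appeared in the literature. Restrictions on the position of sheets in higher dimensions are studied in \cite{Viro}, and the asymptotics of the Betti numbers of surfaces in \cite{Bihan}. Orevkov and Kharlamov \cite{OK} count the arrangements of a given degree. Bonifant and Milnor \cite{BM} ask for an algorithm that decides whether a rooted tree occurs in a given degree.

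Our methods come largely from discrete geometry. When $X$ is a union of hyperplanes, the bound on the number of points at mutual crossing distance $\ell$ is the packing lemma of Chazelle and Welzl \cite{CW} (see also Haussler \cite{Haussler}), and the cutting theorem follows from Guth's polynomial partitioning \cite{Guth}. Those arguments sample or distribute the individual hyperplanes, which is impossible when $X$ is irreducible. The equidistribution scheme in Section \ref{sec:cutting} is Guth's, applied to a different functional. Treating one point of a random sample as the last one added is the ``backwards analysis'' of computational geometry \cite{Seidel}; it also appears in Chazelle's proof of Haussler's lemma \cite[Section 5.3]{Matousek}. Counts of persistent homology classes of nodal sets were developed in \cite{BPPPSS}. There persistence is measured by the values of a function, whereas here it is measured by the number of sheets crossed.

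\subsection{Related problems}
We do not remove the factor $1+\log H$, and we make no attempt to optimize the constants. It would be interesting to find the best constant in the bound for nests as $\ell$ and $d/\ell$ tend to infinity. The results here concern extremal hypersurfaces. For nests of \emph{random} hypersurfaces see \cite{DL, KB}; the typical number of nests of large depth is a natural question for the random lemniscates of \cite{LL} as well.

\subsection{Structure of the paper}
Section \ref{sec:preliminaries} collects classical facts and replaces the crossing distance by a continuous pseudometric. Section \ref{sec:packing} bounds the number of well separated points, and Section \ref{sec:cutting} proves the cutting theorem. The topological consequences are in Section \ref{sec:topology}: the main theorem in Section \ref{sec:homology}, the examples showing that it is sharp in Section \ref{sec:sharp}, and arrangements of spheres in Section \ref{sec:arrangements}.

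\section{Preliminaries}\label{sec:preliminaries}

\subsection{Forms and complete intersections}\label{sec:forms}
A \emph{form} is a real homogeneous polynomial in $x_0,\dots,x_n$, and $\cF_D$ is the space of forms of degree $D$. We write $Z(F)\subset\RP^n$ for the real zero set of $F$, and call the components of $\RP^n\setminus Z(F)$ the \emph{cells} of $F$. A form of even degree is regarded as a function on $\RP^n$, by restricting it to the unit sphere.

A system of forms $F_1,\dots,F_k$ of positive degrees, $0\leq k\leq n-1$, is \emph{nonsingular} if their gradients are independent at every common zero in $\CP^n$. The complex zero set is then smooth and irreducible, and its ideal is $(F_1,\dots,F_k)$; see \cite[Exercises II.8.4 and III.5.5]{Hartshorne}. The real zero set $V$ is a closed manifold of dimension $n-k$, and each nonempty open subset of $V$ is Zariski dense. We use two consequences.
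\begin{itemize}
\item[(a)] The zeros in $V$ of a form outside $(F_1,\dots,F_k)$ have measure zero in $V$. This applies to every nonzero form whose degree is smaller than all the $\deg F_i$.
\item[(b)] If $k\leq n-2$, the forms $F_{k+1}$ of a given positive degree for which $F_1,\dots,F_{k+1}$ is nonsingular are dense (Bertini's theorem).
\end{itemize}

\subsection{Betti numbers}
By \cite[Theorem 3]{Milnor}, a subset of $\R^n$ defined by inequalities $f_1\geq0,\dots,f_p\geq0$ with $\sum\deg f_i=e$ has total Betti number at most $\frac12(2+e)(1+e)^{n-1}$. We need the following projective version.

\begin{lemma}\label{lemma:betti}
Let $G_0,\dots,G_n$ be forms of even degrees at most $D$, where $D\geq1$. Let $Y_i$ be a union of connected components of $\{G_i\geq0\}\subset\RP^n$. Then $b(Y_0\cup\dots\cup Y_n)\leq CD^n$.
\end{lemma}

\begin{proof}
Cover $\RP^n$ by the $n+1$ cubes $Q_a=\{x: x_j^2\leq x_a^2\text{ for all }j\}$. Any intersection of some of the sets $Y_i\cap Q_a$ is open and closed in a subset of an affine chart defined by inequalities of total degree at most $CD$. Its total Betti number is therefore at most $CD^n$. By Mayer--Vietoris, the total Betti number of a finite union of compact semialgebraic sets is at most the sum of those of all their intersections. The number of these intersections depends only on $n$.
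\end{proof}

Taking for $G_0$ minus a homogenized sum of squares, we see that the common real zero set of forms of degree at most $D$ has total Betti number at most $CD^n$.

\subsection{Pseudometrics of bounded degree}\label{sec:metrics}
A \emph{hypersurface of degree $d$} is a set $X=Z(f)$ with $0\neq f\in\cF_d$. Removing repeated factors only lowers the degree, so we assume that $f$ is squarefree. The singular set $\{f=0,\ \nabla f=0\}$ then has dimension at most $n-2$.

A piecewise smooth path is \emph{transverse} to $X$ if its endpoints and corners are not on $X$, and $f$ has only simple zeros along it. For $x,y\notin X$, the \emph{crossing distance} $\crs_X(x,y)$ is the least number of zeros of $f$ along a transverse path from $x$ to $y$. This is a pseudometric. It vanishes exactly on pairs lying in the same cell of $f$, and it is at most $d$, as one sees by using a generic line.

The only property of $\crs_X$ that we need is B\'ezout's inequality. Given forms $F_1,\dots,F_{n-1}$ of positive degrees, let $\Gamma(F_1,\dots,F_{n-1})$ be the set of their real common zeros at which the gradients are independent. It is a one-dimensional manifold, not necessarily compact. We say that a continuous pseudometric $\rho$ on $\RP^n$ has \emph{degree at most $d$} if
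\begin{equation}\label{eq:degree}
\sum_i\rho(a_i,b_i)\ \leq\ d\cdot\deg F_1\cdots\deg F_{n-1}
\end{equation}
for all such forms and for every finite family of disjoint arcs in $\Gamma(F_1,\dots,F_{n-1})$ with endpoints $a_i,b_i$. Here $d$ is any positive real number. Degrees are additive and homogeneous in $\rho$. Applying \eqref{eq:degree} to lines shows that $\rho\leq d$ everywhere. We write $B(x,r)=\{y:\rho(x,y)<r\}$, which is an open set.

\begin{lemma}\label{lemma:smooth}
Let $X$ be a hypersurface of degree at most $d$ and let $K\subset\RP^n\setminus X$ be compact. There is a continuous pseudometric of degree at most $d$ that agrees with $\crs_X$ on $K\times K$.
\end{lemma}

\begin{proof}
Choose a connected open neighborhood $U$ of the identity in $SO(n+1)$ such that $UK$ misses $X$. Let $\nu$ be the Haar measure restricted to $U$, normalized to have mass one, and set
\[
\rho(x,y)=\int_U\crs_X(gx,gy)\,d\nu(g).
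\]
The integrand is bounded, and is defined and locally constant on an open set of full measure. So $\rho$ is a pseudometric. For $x\in K$ the set $Ux$ lies in the cell of $x$, hence $\rho=\crs_X$ on $K\times K$.

Let $\gamma$ be a smooth arc with endpoints $a,b$. The map $(g,t)\mapsto g\gamma(t)$ is a submersion, and the singular set of $X$ is a finite union of manifolds of dimension at most $n-2$. By parametric transversality, $g\gamma$ is transverse to $X$ for almost every $g$. Hence
\begin{equation}\label{eq:arc}
\rho(a,b)\leq\int_U\#(g\gamma\cap X)\,d\nu(g).
\end{equation}
If $\gamma$ is a segment of length $t$ in a line (of total length $\pi$), the average of $\#(g\gamma\cap X)$ over all of $SO(n+1)$ is at most $dt/\pi$. Thus $\rho$ is bounded by a multiple of the round distance, and is continuous.

If $\gamma_i$ are disjoint arcs in $\Gamma(F_1,\dots,F_{n-1})$, then for almost every $g$ the points of $\bigcup_i g\gamma_i\cap X$ are nondegenerate common zeros of $f$ and the $F_j\circ g^{-1}$. B\'ezout's inequality and \eqref{eq:arc} give \eqref{eq:degree}.
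\end{proof}

\section{Geometry: the number of well separated points}\label{sec:packing}

\begin{thm}\label{thm:packing}
Let $\rho$ be a continuous pseudometric on $\RP^n$ of degree at most $d$. If $N\geq2$ points have mutual distances at least $r>0$, then $N\leq C(d/r)^n$.
\end{thm}

The proof has two parts. We first prove a dichotomy on a complete intersection, using a random construction, and then iterate it.

\subsection{A long curve or a hypersurface}

\begin{lemma}\label{lemma:dichotomy}
Let $D\geq4$ be even and put $M=\dim\cF_{D-2}$. Let $F_1,\dots,F_k$, with $0\leq k\leq n-2$, be a nonsingular system of forms of even degrees greater than $D$. Let $V$ be its real zero set and $m=n-k$. Let $s>0$, and let $W_1,\dots,W_L$ be nonempty open subsets of $V$ at mutual $\rho$-distances at least $2s$, with $L\geq4M$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There are $h_1,\dots,h_{m-1}\in\cF_D$ such that $\Gamma(F_1,\dots,F_k,h_1,\dots,h_{m-1})$ contains at least $M/4$ disjoint arcs, each with endpoints at distance greater than $s/2$.
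\item[(ii)] There is a form $J\notin(F_1,\dots,F_k)$, with $D<\deg J\leq nD+\sum_j\deg F_j$, such that for at least $L/2$ indices $i$ some point of $V\cap Z(J)$ is at distance less than $s$ from $W_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu$ be a probability measure on $V$, absolutely continuous with respect to volume, that gives mass $1/L$ to each $W_i$. Let $p_1,\dots,p_M$ be independent points with law $\mu$. Denote by $E'\subset\cF_D$ the space of forms vanishing at $p_1,\dots,p_{M-1}$, and by $E\subset E'$ the space of those that also vanish at $p_M$. Fix an inner product on $\cF_D$, so that each subspace carries a standard Gaussian measure.

\smallskip
\emph{Step 1: the Jacobian.} Given $p_1,\dots,p_{M-1}$, let $g_1,\dots,g_m$ be independent standard Gaussian elements of $E'$, chosen independently of $p_M$. Set
\[
J=\det\big(x,\nabla F_1,\dots,\nabla F_k,\nabla g_1,\dots,\nabla g_m\big).
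\]
This is a form of degree $1+\sum_j(\deg F_j-1)+m(D-1)$, which lies in the range stated in (ii). The gradient of a form and the gradient of its restriction to the sphere differ by a multiple of $x$. So at a point of $V$ the form $J$ is nonzero exactly when the functions $g_1|_V,\dots,g_m|_V$ have independent differentials.

Since $M-1<\dim\cF_{D-2}$, some nonzero $q\in\cF_{D-2}$ vanishes at $p_1,\dots,p_{M-1}$, and then $q\,\cF_2\subset E'$. By (a) in Section \ref{sec:forms}, $q$ is nonzero almost everywhere on $V$. This has two consequences.

First, $q(p_M)\neq0$ almost surely, and so $E$ is a hyperplane in $E'$.

Second, $J\notin(F_1,\dots,F_k)$ almost surely. Indeed, fix $y\in V$ with $q(y)\neq0$. Choose linear forms $\lambda_0,\dots,\lambda_m$ such that $\lambda_0(y)\neq0$, while $\lambda_1,\dots,\lambda_m$ vanish at $y$ and have independent differentials on $T_yV$. The value $J(y)$ is a polynomial function of $(g_1,\dots,g_m)\in(E')^m$, and it is nonzero for $g_j=q\lambda_0\lambda_j$. Hence it is nonzero almost surely.

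Let $\theta$ be the probability that $J$ has a zero in $V\cap B(p_M,s)$. Suppose that $\theta\geq1/2$. Since $J$ and $p_M$ are independent, there is an outcome $J\notin(F_1,\dots,F_k)$ for which the set of points $p$ such that $J$ has a zero in $V\cap B(p,s)$ has $\mu$-measure at least $1/2$. This set meets at least $L/2$ of the $W_i$, which is (ii). From now on we assume that $\theta<1/2$.

\smallskip
\emph{Step 2: a curve through all the points.} Condition on $p_1,\dots,p_M$ and let $u\in E'$ be a unit vector orthogonal to $E$. Write $g_j=v_ju+g_j'$. Then $g_1',\dots,g_m'$ are independent standard Gaussians in $E$, independent of $v=(v_1,\dots,v_m)$. Choose an orthogonal matrix $R$, depending measurably on $v$, with $Rv=(0,\dots,0,|v|)$, and set
\[
h_i=\sum_{j=1}^mR_{ij}\,g_j,\qquad i=1,\dots,m.
\]
For $i<m$ we have $h_i=\sum_jR_{ij}g_j'$. Therefore, given $p_1,\dots,p_M$, the forms $h_1,\dots,h_{m-1}$ are independent standard Gaussians in $E$. The space $E$ does not depend on the order of the points. We conclude that
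\begin{equation}\label{eq:symmetry}
\text{the law of }(p_1,\dots,p_M;h_1,\dots,h_{m-1})\text{ is symmetric in }p_1,\dots,p_M.
\end{equation}
Also, replacing the $g_j$ by the $h_j$ changes $J$ at most by a sign.

Let $\Gamma=\Gamma(F_1,\dots,F_k,h_1,\dots,h_{m-1})$. Call $p_t$ \emph{good} if $\Gamma\cap B(p_t,s)$ contains an arc from $p_t$ to a point at distance greater than $s/2$ from $p_t$.

We claim that $p_M$ is good whenever $J$ has no zero in $V\cap B(p_M,s)$. In that case every common zero of $F_1,\dots,F_k,h_1,\dots,h_{m-1}$ in $B(p_M,s)$ belongs to $\Gamma$. So $\Gamma\cap B(p_M,s)$ is a one-dimensional manifold that contains $p_M$ and is closed in $B(p_M,s)$. Moreover, the function $h_m$ has no critical point on it. If the component of $p_M$ were contained in the closed set $\{\rho(p_M,\cdot)\leq s/2\}$, it would be compact, and $h_m$ would have a maximum on it. This proves the claim.

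\smallskip
\emph{Step 3: counting.} By the claim, $p_M$ is good with probability greater than $1/2$. By \eqref{eq:symmetry} the same is true of each $p_t$. The probability that $p_t$ lies in the same $W_i$ as another of the points is less than $M/L\leq1/4$. So the expected number of good points that are alone in their $W_i$ exceeds $M/4$, and there is an outcome with at least $M/4$ such points. The balls of radius $s$ around them are disjoint, and (i) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:packing}}
Let $y_1,\dots,y_N$ be the points and put $s=r/(2n+2)$, so that the balls $B(y_i,(n+1)s)$ are disjoint. We must show that
\begin{equation}\label{eq:goal}
s\leq C\,d\,N^{-1/n}.
\end{equation}
Define $c_0=1$ and $c_{k+1}=2(kc_k+n)$. Let $D$ be the largest even integer not exceeding $\e N^{1/n}$. Since $\rho\leq d$, the inequality \eqref{eq:goal} is trivial for bounded $N$, so for any fixed $\e$ we may assume that $D\geq4$. Then $M=\dim\cF_{D-2}$ is comparable to $D^n$. Using Lemma \ref{lemma:betti}, we fix $\e>0$, depending only on $n$, so small that:
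\begin{itemize}
\item $4M\leq2^{-n}N$;
\item the common real zero set of any forms of degree at most $c_{n-1}D$ has at most $2^{-n}N$ components.
\end{itemize}
For $0\leq k\leq n-1$ consider the following statement.
\begin{itemize}
\item[$(*_k)$] There is a nonsingular system $F_1,\dots,F_k$, of even degrees in $(D,c_kD]$, whose real zero set $V_k$ meets at least $2^{-k}N$ of the balls $B(y_i,(k+1)s)$.
\end{itemize}
The statement $(*_0)$ holds with $V_0=\RP^n$. Let $k\leq n-2$ and assume $(*_k)$. We show that either \eqref{eq:goal} or $(*_{k+1})$ holds. Apply Lemma \ref{lemma:dichotomy} to the nonempty sets among $V_k\cap B(y_i,(k+1)s)$.

In case (i), the inequality \eqref{eq:degree} gives
\[
\frac M4\cdot\frac s2\ \leq\ d\,(c_kD)^kD^{n-k-1}.
\]
Hence $s\leq Cd/D$, which is \eqref{eq:goal}.

In case (ii), for at least $2^{-k-1}N$ indices $i$ the form $J$ has a zero $z_i$ in $V_k\cap B(y_i,(k+2)s)$. By (a), the component of $z_i$ in this set also contains a point $z_i'$ with $J(z_i')\neq0$. For small $\eta>0$ the form
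\[
J^2-\eta\,|x|^{2\deg J}
\]
is negative at all the $z_i$ and positive at all the $z_i'$. By (b) there is a nearby form $F_{k+1}$ with the same signs at these points and with $F_1,\dots,F_{k+1}$ nonsingular. It vanishes somewhere on each of the chosen components, and its degree is even and lies in $(D,c_{k+1}D]$. This is $(*_{k+1})$.

It remains to deduce \eqref{eq:goal} from $(*_{n-1})$. The curve $V_{n-1}$ meets at least $2^{-n+1}N$ of the balls $B(y_i,ns)$, and it has at most $2^{-n}N$ components. So for at least $2^{-n}N$ of these indices the larger ball $B(y_i,(n+1)s)$ contains no entire component. For each such $i$, follow $V_{n-1}$ from a point of $B(y_i,ns)$ until the distance from $y_i$ first equals $(n+\frac12)s$. The arcs obtained are disjoint, and each has endpoints at distance greater than $s/2$. By \eqref{eq:degree},
\[
2^{-n}N\cdot\frac s2\ \leq\ d\,(c_{n-1}D)^{n-1},
\]
and \eqref{eq:goal} follows. \qed

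\begin{cor}\label{cor:nests}
If a nonsingular hypersurface of degree $d$ has $N\geq1$ disjoint nests of depth $\ell$, then $N\leq C(d/\ell)^n$.
\end{cor}

\begin{proof}
Choose a point outside $X$ in the innermost domain of each nest. These points have mutual crossing distances at least $2\ell$. For $N\geq2$ apply Lemma \ref{lemma:smooth} and Theorem \ref{thm:packing}. For $N=1$ use $\ell\leq d$.
\end{proof}

\begin{remark}
If $\ell_1\geq\dots\geq\ell_k$ are the depths of disjoint nests, then $\ell_j\leq Cd\,j^{-1/n}$ for each $j$. Summing gives $\ell_1+\dots+\ell_k\leq Cd\,k^{1-1/n}$. This is the bound that a connected curve of degree $Ck^{1-1/n}$ through the $k$ centers would give.
\end{remark}

\section{More Geometry: cutting into small cells}\label{sec:cutting}

\begin{thm}\label{thm:cutting}
Let $\rho$ be a continuous pseudometric on $\RP^n$ of degree at most $d$, and let $D\geq1$. There is a nonzero form of even degree at most $D$ all of whose cells have $\rho$-diameter at most $Cd/D$.
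\end{thm}

\subsection{Few cells are long}

\begin{lemma}\label{lemma:long}
There is $C_1=C_1(n)$ with the following property. Let $\rho$ have degree at most $d$, let $P$ be a nonzero form of degree at most $\Delta$, where $\Delta\geq1$ is real, and let $L\geq1$ be an integer. Then at most $C_1\Delta^n/L$ cells of $P$ have $\rho$-diameter greater than $Ld/\Delta$.
\end{lemma}

\begin{proof}
Each such cell is connected. By the intermediate value theorem it contains points $z_0,\dots,z_L$ with $\rho(z_0,z_j)=jd/\Delta$. Let $K$ be the set of all the points chosen in all these cells. By Lemma \ref{lemma:smooth} there is a continuous pseudometric $\sigma$ of degree at most $\Delta$ that agrees on $K\times K$ with the crossing distance of $Z(P)$. The pseudometric
\[
\rho'=\rho+\frac d\Delta\,\sigma
\]
has degree at most $2d$. Two points of $K$ in the same cell have $\rho\geq d/\Delta$, and two points in different cells have $\sigma\geq1$. So the points of $K$ have mutual $\rho'$-distances at least $d/\Delta$. Theorem \ref{thm:packing} gives $\#K\leq C(2\Delta)^n$, and each of the cells contributes $L+1$ points.
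\end{proof}

\subsection{Equidistribution}
We use the following result of Guth \cite[Theorem 1.2]{Guth}. Let $\Sigma=\prod_{j=1}^tS^{2^{j-1}}$. Suppose that for each nonempty $I\subset\{1,\dots,t\}$ we are given a continuous function $f_I:\Sigma\to\R$ that is odd in the $j$-th factor for $j\in I$ and even in the $j$-th factor for $j\notin I$. Then the functions $f_I$ have a common zero.

\begin{proof}[Proof of Theorem \ref{thm:cutting}]
Let $t\geq1$. For $j=1,\dots,t$ choose an even integer $D_j\leq C2^{j/n}$ and a subspace of $\cF_{D_j}$ of dimension $2^{j-1}+1$. Identify its unit sphere with $S^{2^{j-1}}$. A point of $\Sigma$ is then a tuple $\mathbf P=(P_1,\dots,P_t)$ of nonzero forms. Their product $P$ has even degree at most
\[
\Delta=C_2\,2^{t/n},\qquad C_2=C_2(n)\geq1.
\]
Fix an integer $L>C_1C_2^n$ depending only on $n$. Call a path \emph{long} if its endpoints are at $\rho$-distance greater than $Ld/\Delta$. By Lemma \ref{lemma:long}, for every $\mathbf P\in\Sigma$,
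\begin{equation}\label{eq:few}
\text{fewer than $2^t$ cells of $P$ contain a long path.}
\end{equation}

For a sign vector $\omega\in\{\pm1\}^t$ define
\[
\varphi_\omega(\mathbf P)=\sup_{\gamma\text{ long}}\ \min_{1\leq j\leq t}\ \min_{x\in\gamma}\ \max\{\omega_jP_j(x),0\},
\]
with the value $0$ if there are no long paths. This function is $1$-Lipschitz for the uniform norm, hence continuous. It is positive exactly when the set $\{\omega_1P_1>0,\dots,\omega_tP_t>0\}$ contains a long path. Changing the sign of $P_j$ has the same effect as changing the sign of $\omega_j$. So the functions
\[
f_I=\sum_\omega\Big(\prod_{j\in I}\omega_j\Big)\varphi_\omega
\]
satisfy the hypothesis of Guth's theorem, and they vanish at a common point $\mathbf P$. The numbers $f_I(\mathbf P)$ are the nontrivial Fourier coefficients of $\omega\mapsto\varphi_\omega(\mathbf P)$. Therefore $\varphi_\omega(\mathbf P)$ does not depend on $\omega$.

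If this common value were positive, each of the $2^t$ sign vectors would give a different cell containing a long path, contrary to \eqref{eq:few}. So it is zero. The signs of the $P_j$ are constant on each cell, and thus no cell contains a long path. Cells are path connected, so they all have diameter at most $Ld/\Delta$.

If $D\geq C_22^{1/n}$, take the largest $t$ with $\Delta\leq D$; then $\Delta\geq D/2$. For smaller $D$ take the constant form $1$ and use $\rho\leq d$.
\end{proof}

\begin{cor}\label{cor:cutting}
Let $X$ be a hypersurface of degree $d$ and let $D\geq1$. There is a nonzero form $P$ of degree at most $D$ such that $\crs_X(x,y)\leq Cd/D$ for all $x,y\notin X$ in the same cell of $P$.
\end{cor}

\begin{proof}
Exhaust $\RP^n\setminus X$ by increasing compact sets $K_i$. Let $\rho_i$ be given by Lemma \ref{lemma:smooth} for $K_i$, and let $P_i$ be given by Theorem \ref{thm:cutting} for $\rho_i$. After normalizing and passing to a subsequence, the $P_i$ have the same degree and converge to a nonzero form $P$. A path from $x$ to $y$ that avoids $Z(P)$ also avoids $Z(P_i)$ for large $i$. For such $i$, if also $x,y\in K_i$, we have $\crs_X(x,y)=\rho_i(x,y)\leq Cd/D$.
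\end{proof}

\section{Topology}\label{sec:topology}

\subsection{Homology at depth $\ell$}\label{sec:homology}

\begin{thm}\label{thm:homology}
Let $X\subset\RP^n$ be a hypersurface of degree $d$. Let $A,B\subset\RP^n\setminus X$ be nonempty compact sets with $\crs_X(a,b)\geq\ell\geq1$ for all $a\in A$ and $b\in B$. Then the map $H_*(A)\to H_*(\RP^n\setminus B)$ has rank at most $C(d/\ell)^n$.
\end{thm}

\begin{proof}
We will find a set $Y$ with $A\subset Y\subset\RP^n\setminus B$ and $b(Y)\leq C(d/\ell)^n$. The map factors through $H_*(Y)$, so this suffices.

Let $\rho$ be given by Lemma \ref{lemma:smooth} for $K=A\cup B$. Note that $\ell\leq d$. By Theorem \ref{thm:cutting} there is a nonzero form $P$ of even degree at most $Cd/\ell$ whose cells have $\rho$-diameter at most $\ell/4$.

The cells give no control along $Z(P)$, so we use several rotated copies of $P$. By uniform continuity, all rotations $g$ near the identity satisfy $\rho(x,gx)\leq\ell/8$ for every $x$. For such $g$ the cells of $P\circ g^{-1}$ have diameter at most $\ell/2$. We choose such rotations $g_0,\dots,g_n$ one at a time, so that the forms $P_i=P\circ g_i^{-1}$ have no common zero in $\RP^n$. Start with $g_0$ the identity. Given $g_0,\dots,g_{i-1}$, write $Z(P_0)\cap\dots\cap Z(P_{i-1})$ as a finite union of connected semialgebraic analytic manifolds \cite[Section 2.9]{BCR}. Pick a point in each, and choose $g_i$ so that $P_i$ vanishes at none of these points. Then the dimension of the common zero set drops at each step. It starts at most at $n-1$, so it ends empty.

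By compactness there is $\eta>0$ with $\max_iP_i^2\geq\eta$ on $\RP^n$. Let $Y_i$ be the union of those components of $\{P_i^2\geq\eta\}$ that meet $A$, and let $Y=Y_0\cup\dots\cup Y_n$. Clearly $A\subset Y$. Each of these components lies in a cell of $P_i$, so it has diameter at most $\ell/2$ and misses $B$. Finally, Lemma \ref{lemma:betti}, applied to the forms $P_i^2-\eta|x|^{2\deg P}$, gives $b(Y)\leq C(d/\ell)^n$.
\end{proof}

\begin{cor}\label{cor:parallel}
If a nonsingular hypersurface $X$ of degree $d$ contains $\ell$ parallel copies of $M$, then $b(M)\leq C(d/\ell)^n$.
\end{cor}

\begin{proof}
For $\ell=1$ use $b(M)\leq b(X)\leq Cd^n$. For $\ell\geq2$, identify $M\times[0,\ell+1]$ with its image, put $j=\lfloor\ell/2\rfloor\geq\ell/3$, and take
\[
A=M\times\{j+\tfrac12\},\qquad B=M\times\{0,\ell+1\}.
\]
Every path from $A$ to $B$ crosses $X$ at least $j$ times. The set $M\times(0,\ell+1)$ is open and closed in $\RP^n\setminus B$, and it deformation retracts to $A$. So $H_*(A)\to H_*(\RP^n\setminus B)$ is injective, and Theorem \ref{thm:homology} applies.
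\end{proof}

\subsection{Sharpness}\label{sec:sharp}
Let $T_m$ be the Chebyshev polynomial of degree $m\geq2$, and consider on $\R^n$ the function
\[
\Phi(x)=T_m(x_1)^2+\dots+T_m(x_n)^2 .
\]
The polynomial $T_m^2$ has $m$ nondegenerate minima with value $0$, separated by $m-1$ nondegenerate maxima with value $1$. So $\Phi$ is a proper Morse function, and its critical points of index $j$ have value $j$. Its gradient flow is a product. The descending manifolds are therefore the open faces of the cubical grid whose vertices are the $m^n$ zeros of $\Phi$. For $i<\tau<i+1$, the set $\{\Phi\leq\tau\}$ has the homotopy type of the $i$-skeleton of this grid.

\begin{prop}\label{prop:sharp}
Let $d\geq4\ell$ and $0\leq i\leq n-1$. There are a nonsingular hypersurface of degree at most $d$ and sets $A,B$ as in Theorem \ref{thm:homology} for which $H_i(A)\to H_i(\RP^n\setminus B)$ has rank at least $(d/8\ell)^n$.
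\end{prop}

\begin{proof}
Put $m=\lfloor d/2\ell\rfloor\geq2$ and choose $i<\tau_0<\dots<\tau_{\ell+1}<i+1$. Let $X$ be defined by $\prod_{j=1}^\ell(\Phi-\tau_j)=0$. It has degree $2m\ell\leq d$, no real points at infinity, and no real singular points. Take
\[
A=\{\Phi\leq\tau_0\},\qquad B=\{\Phi=\tau_{\ell+1}\}.
\]
These sets are at crossing distance $\ell$. The set $\{\Phi<\tau_{\ell+1}\}$ is open and closed in $\RP^n\setminus B$ and deformation retracts to $A$, so the map is injective.

The boundaries of the $(i+1)$-dimensional faces parallel to a fixed coordinate subspace are independent cycles in the $i$-skeleton. Hence $b_i(A)\geq(m-1)^n\geq(d/8\ell)^n$. A small perturbation makes $X$ nonsingular over $\mathbb C$ as well.
\end{proof}

For $i=0$ this hypersurface consists of $m^n$ disjoint nests of depth $\ell$, so Corollaries \ref{cor:nests} and \ref{cor:parallel} are sharp too. For surfaces we can also prescribe the genus.

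\begin{cor}\label{cor:genus}
The least degree of a nonsingular surface in $\RP^3$ containing $\ell$ parallel copies of a closed connected orientable surface of genus $g$ lies between $c\,\ell(g+1)^{1/3}$ and $C\ell(g+1)^{1/3}$.
\end{cor}

\begin{proof}
The lower bound is Corollary \ref{cor:parallel}. For the upper bound take $n=3$ and the least $m\geq2$ with $2m^3-3m^2+1\geq g$. The left side is the first Betti number of the $1$-skeleton of the grid. So this graph has a connected spanning subgraph $\mathcal G$ with first Betti number exactly $g$.

The edges of the grid correspond to the critical points of $\Phi$ of index one. These lie in a product of three sets of $2m-1$ points each. By interpolation there is a polynomial $\psi$ of degree at most $6m$ that is negative at the critical points corresponding to edges of $\mathcal G$, and positive at the others of index one.

Work in a large ball and let $\e>0$ be small. The critical points of $\Phi+\e\psi$ with value at most $1$ are then the $m^3$ minima and the saddles corresponding to $\mathcal G$, and $1$ is a regular value. Thus $\{\Phi+\e\psi\leq1\}$ consists of $m^3$ balls joined by handles along $\mathcal G$. Its boundary is a connected surface of genus $g$. For small $\eta>0$, the zero set of
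\[
\prod_{j=1}^\ell(\Phi+\e\psi-1-j\eta)
\]
contains $\ell$ parallel copies of that surface, and so does a small nonsingular perturbation. The degree is at most $6m\ell$.
\end{proof}

\subsection{Arrangements of spheres}\label{sec:arrangements}
An arrangement will be built from the outside in, by inserting all the spheres of one height at once.

\begin{lemma}\label{lemma:spheres}
Let $U_1,\dots,U_N\subset\R^n$ be nonempty open sets, not necessarily distinct. There is a form of degree at most $CN^{1/n}$, without real singular points, whose zero set in $\RP^n$ is the boundary of $N$ disjoint smooth balls, the $i$-th of which lies in $U_i$.
\end{lemma}

\begin{proof}
Let $e\leq CN^{1/n}$ be such that the polynomials of degree at most $e$ on $\R^n$ form a space of dimension at least $N$. Choose points $p_i\in U_i$ one at a time, so that the evaluations at these points are independent functionals on that space. There are then polynomials $L_i$ of degree at most $e$ with $L_i(p_j)=\delta_{ij}$. Set
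\[
G=\Big(1-\sum_iL_i\Big)^2+\sum_iL_i^2\,|x-p_i|^2 .
\]
Then $G(p_j)=0$ for all $j$. At each point, either $|1-\sum L_i|\geq1/2$ or $\sum L_i^2\geq1/(4N)$. Hence
\[
G(x)\ \geq\ \min\Big\{\frac14,\ \frac1{4N}\min_i|x-p_i|^2\Big\}.
\]
So the $p_i$ are nondegenerate minima, and for small $\e>0$ the set $\{G\leq\e\}$ consists of $N$ small balls around them. For $\eta>0$ small enough, the zero set of $G-\e+\eta|x|^{2e+4}$ is a small perturbation of the boundary of these balls. Since $\deg G\leq2e+2$, its homogenization has no real zeros at infinity.
\end{proof}

\begin{thm}\label{thm:arrangements}
For every arrangement $\cA$ of spheres in $\RP^n$,
\[
c\,w(\cA)\ \leq\ \deg\cA\ \leq\ C\sum_{h=1}^HN_h^{1/n}\ \leq\ C\,w(\cA)\,(1+\log H).
\]
\end{thm}

\begin{proof}
Two spheres of the same height are never nested. So $\cA$ has $N_h$ disjoint nests of depth $h$, and the first inequality follows from Corollary \ref{cor:nests}. The last inequality follows from $N_h^{1/n}\leq w(\cA)/h$.

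For the middle one, let $\cA_h$ be the union of the spheres of height at least $h$. Then $\cA_{H+1}$ is empty and $\cA_1=\cA$. The spheres of height $h$ bound $N_h$ disjoint balls in the complement of $\cA_{h+1}$. By the disc theorem \cite[Chapter 8]{Hirsch}, the isotopy class of $\cA_h$ is determined by $\cA_{h+1}$ together with the number of these balls in each component of its complement.

Suppose that a form $f_{h+1}$ without real singular points has zero set isotopic to $\cA_{h+1}$; we start with $f_{H+1}=1$. Apply Lemma \ref{lemma:spheres} to the affine parts of the cells of $f_{h+1}$, each listed as many times as it is to receive a ball. Let $f_h$ be the product of $f_{h+1}$ and the resulting form. The two factors have disjoint real zero sets. So $f_h$ has no real singular points, and its zero set is isotopic to $\cA_h$.

The final form $f_1$ has degree at most $C\sum_hN_h^{1/n}$. A small perturbation makes it nonsingular without changing the isotopy class of its real zero set.
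\end{proof}

\end{document}
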